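\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Sc}{\mathrm{scal}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}

\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\title{Dynamically Stable Einstein Manifolds of Arbitrarily Small Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct simply connected closed Einstein $7$-manifolds with $\Ric=6g$ and arbitrarily small diameter. This disproves the conjecture that the diameter of a positive Einstein manifold is bounded below in terms of its dimension. The metrics have no Killing fields, and they are strictly linearly stable and dynamically stable under the Ricci flow. We obtain them by gluing Atiyah--Hitchin manifolds of both orientations into a circle bundle over a rigid Calabi--Yau threefold.
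\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a closed Einstein manifold with $\Ric=\lambda g$. Then $g$ is a stationary point of the volume-normalized Ricci flow. The linearized flow is governed by the Einstein operator $\Delta_E=\nabla^*\nabla-2\mathring R$, acting on symmetric $2$-tensors which are trace-free and divergence-free (TT).

\begin{definition}
The metric $g$ is \emph{strictly stable} if $\Delta_E$ is positive on TT-tensors. It is \emph{dynamically stable} if the normalized Ricci flow starting sufficiently close to $g$ in the smooth topology exists for all times and, modulo diffeomorphisms, stays close to $g$ and converges to an Einstein metric.
\end{definition}

Kr\"oncke and Yudowitz \cite{KY} showed that a Poincar\'e--Einstein manifold is dynamically stable exactly when it satisfies a volume comparison for nearby metrics. For closed manifolds, criteria of this kind are due to Haslhofer--M\"uller \cite{HM} and Kr\"oncke \cite{K15,K20}. When $\lambda>0$, the volume comparison takes the following form.

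\begin{definition}
A closed Einstein manifold $(M,g)$ with $\lambda>0$ has the \emph{local volume comparison property} if $\vol(g')\le\vol(g)$ for all metrics $g'$ which are $C^2$-close to $g$ and satisfy $\Sc_{g'}\geq n\lambda$.
\end{definition}

These criteria leave open which Einstein manifolds satisfy them. For $\lambda>0$, stable examples are scarce. To our knowledge, all strictly stable examples found so far are locally homogeneous, and the first non-symmetric one is recent \cite{SSW}; see the survey \cite{SS}.

A second question about positive Einstein manifolds comes from the AdS/CFT correspondence. There, a Poincar\'e--Einstein $4$-manifold appears as one factor of a product, whose other factor is a closed Einstein $7$-manifold of comparable positive Ricci curvature. The theory is effectively four-dimensional only if the second factor is small. Whether this can happen is the geometric form of the problem of scale separation \cite{GSVW}. Collins, Jafferis, Vafa, Xu and Yau \cite{CJVXY} studied sphere quotients and Sasaki--Einstein manifolds and conjectured that it cannot: if $\Ric=(n-1)g$, then the diameter should be bounded below, and the first nonzero eigenvalue $\lambda_1$ of the Laplacian bounded above, in terms of $n$ alone.

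Our two main results address both questions with one family of examples.

\begin{theorem}[Small diameter]\label{thm_diam}
There are a constant $C$ and, for all large $N\in\mathbb N$, simply connected closed Einstein manifolds $(M_N^7,g_N)$ such that
\[
\Ric_{g_N}=6g_N,\qquad C^{-1}N^{-1}\le\diam(M_N,g_N)\le CN^{-1},\qquad \lambda_1(M_N,g_N)\ge C^{-1}N^2 .
\]
These manifolds have no nontrivial Killing fields.
\end{theorem}

\begin{theorem}[Dynamical stability]\label{thm_stab}
The smallest eigenvalue $\mu_N$ of $\Delta_E$ on the TT-tensors of $(M_N,g_N)$ satisfies $\liminf\mu_N\ge72$. For large $N$, the metric $g_N$ is strictly stable and dynamically stable, and it has the local volume comparison property.
\end{theorem}

In particular, there are infinitely many pairwise non-homothetic, simply connected, inhomogeneous Einstein $7$-manifolds which attract all nearby Ricci flows.

The bound on $\mu_N$ is much stronger than the inequality $\Delta_E\ge-9$, which is the classical stability criterion for the products above \cite{DNP}. By \cite{K17}, this inequality also implies linear stability of the Ricci-flat cone over $M_N$ and of the cone $dt^2+\sinh^2(t)g_N$, which is Poincar\'e--Einstein away from its tip. We make no claim about supersymmetry or about dual field theories.

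By a \emph{rigid Calabi--Yau threefold} we mean a simply connected projective manifold of complex dimension three with trivial canonical bundle and $h^{2,1}=0$. Both theorems follow from a general construction.

\begin{theorem}[Gluing]\label{thm_glue}
Let $X$ be a rigid Calabi--Yau threefold and let $\sigma$ be an antiholomorphic involution with nonempty fixed set $L$. Suppose that $L$ has an orientation for which $[L]=0$ in $H_3(X;\Z)$. Then there are manifolds $(M_N,g_N)$ with all the properties in Theorems \ref{thm_diam} and \ref{thm_stab}, such that $(M_N,N^2g_N)$ converges in the Gromov--Hausdorff sense to $X/\sigma$ with a Ricci-flat K\"ahler metric on $X$.
\end{theorem}

The idea is as follows. Take a circle bundle over $X$ whose fibres have length of order $N^{-2}$ and whose Chern class is $N$ times an ample class. Its Ricci curvature has size $N^{-2}$, and is positive along the fibres and negative along the base. Divide by $\sigma$ and insert Atiyah--Hitchin manifolds along $L$. These have negative mass, and on average they contribute Ricci curvature of the same size with the opposite signs. The two contributions can be balanced so that their sum is a positive multiple of the metric. The hypothesis $[L]=0$ makes the construction topologically possible, and rigidity of $X$ leads to stability.

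This balancing mechanism comes from physics. The Atiyah--Hitchin manifold describes an orientifold six-plane \cite{Sen}, and such planes are balanced against large fluxes in \cite{DGKT}. The closest earlier work is by Cribiori, Junghans, Van Hemelryck, Van Riet and Wrase \cite{CJVVW}. They proposed small Einstein $7$-manifolds fibred over a nilmanifold quotient, based on a perturbative calculation away from the orientifold planes. Our configuration is different: the base is Calabi--Yau, and planes of opposite orientations cancel each other's charges. On the analytic side, our model is Foscolo's use of ALF spaces to construct collapsing K3 metrics \cite{Fos}. Thin circle bundles over noncompact Calabi--Yau threefolds were used in \cite{FHN}. Gluing with both orientations was studied for Eguchi--Hanson spaces in \cite{BK}.

Section \ref{sec_models} treats the Einstein operator on the two model spaces. In Section \ref{sec_example}, we find a threefold which satisfies the hypotheses of Theorem \ref{thm_glue}. Section \ref{sec_approx} constructs approximate Einstein metrics, Section \ref{sec_linear} contains the linear estimates, and Section \ref{sec_reduction} reduces the Einstein equation to finite dimensions. The main theorems are proved in Section \ref{sec_proofs}.

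\section{The Einstein Operator on the Model Spaces}\label{sec_models}

We write $\Delta=\nabla^*\nabla$, $\delta=-\mathrm{div}$ and $\delta^*\xi=\frac12\mathcal L_{\xi^\sharp}g$. The Bianchi operator is $\beta(h)=\delta h+\frac12d\tr h$. The linearized Ricci tensor is
\begin{equation}\label{lin_ric}
D\Ric(h)=\tfrac12\Delta_Eh+\tfrac12(\Ric\circ h+h\circ\Ric)-\delta^*\beta(h).
\end{equation}
The letter $P$ denotes either $\Delta$ on $1$-forms or $\Delta_E$ on all symmetric $2$-tensors. We fix the weight $a=\frac14$.

Let $S\to\R^3\setminus\{0\}$ be the circle bundle whose fibre at $x$ is the set of lines in $x^\perp$. It is the unit circle bundle of the complex line bundle $(x^\perp)^{\otimes2}$. Let $\eta_0$ be its $SO(3)$-invariant connection form, with period $2\pi$. The involution $(x,l)\mapsto(-x,l)$ of $S$ changes the sign of $\eta_0$.

The Atiyah--Hitchin manifold $(A,g_A)$ has the following properties \cite{AH,GM}. It is a complete hyperk\"ahler $4$-manifold with an isometric action of $SO(3)$. The principal isotropy group is the group of diagonal matrices. Outside a compact set, $A$ is equivariantly identified with the quotient of $S|_{\{|x|>R\}}$ by the involution, and
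\begin{equation}\label{AH}
g_A=\Big(1-\frac2{|x|}\Big)dx^2+\Big(1-\frac2{|x|}\Big)^{-1}\eta_0^2+O(e^{-c|x|})
\end{equation}
with all derivatives. In particular, $|\Rm|=O(|x|^{-3})$.

The fundamental group of the end is the quaternion group $\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$, where $\mathbf i$ is the fibre of $S$. It surjects onto $\pi_1(A)=\Z_2$ with kernel generated by $\mathbf j$. Rotating all fibres by half a period preserves $\eta_0$ and exchanges the subgroups generated by $\mathbf j$ and $\mathbf k$.

\begin{lemma}\label{lem_AH}
Let $m\ge0$, and let $h$ be a $1$-form or a symmetric $2$-tensor on $A\times\R^3$ with $(P+m)h=0$. If $h$ is bounded and $|h|\le C|x|^{-a}$ on the end of $A$, uniformly in the $\R^3$-variable, then $h=0$.
\end{lemma}

\begin{proof}
Orient $A$ so that the K\"ahler forms trivialize $\Lambda^+$. Since $S^2_0T^*A=\Lambda^+\otimes\Lambda^-$, our bundles split into parallel summands isomorphic to $\R$, $T^*A$ or $\Lambda^-$. On each summand, $P=\Delta_{\R^3}+D$. Here $D$ is the rough Laplacian in the first two cases and the Hodge Laplacian in the third.

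By \cite[Lemma A.1]{Wal}, a bounded solution of $(\Delta_{\R^3}+D')h=0$ is constant along $\R^3$ whenever $D'$ is a nonnegative, formally self-adjoint, uniformly elliptic operator with $C^1$-bounded coefficients, on a manifold of bounded geometry and subexponential volume growth. We apply this to $D'=D+m$ and may thus regard $h$ as a section over $A$. In the first two cases, $|h|$ is subharmonic and tends to zero, so $h=0$.

It remains to consider an anti-self-dual form $\gamma$ with $(D+m)\gamma=0$. We use the following observation. Suppose that $v\ge0$ is $O(|x|^{-b_0})$ for some $b_0>0$, and that $\Delta v\le C|x|^{-3}v$ wherever $v>0$. Then $v=O(|x|^{-b})$ for every $b<1$. Indeed,
\[
\Delta|x|^{-b}=(b(1-b)+o(1))|x|^{-b-2},
\]
so $|x|^{-b}$ is a positive supersolution near infinity for $0<b<1$. We compare $v$ with $C'|x|^{-b}+\tau|x|^{-b'}$, where $0<b'<\min(b_0,1)$, and let $\tau\to0$.

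The observation applies to $v=|\gamma|$. Let $\varphi$ be a standard cutoff function at radius $t$. As $A$ has cubic volume growth,
\[
\int\langle(D+m)(\varphi\gamma),\varphi\gamma\rangle=\int|d\varphi|^2|\gamma|^2\longrightarrow0\qquad(t\to\infty).
\]
Hence $\gamma$ is closed. The refined Kato inequality $|\nabla\gamma|^2\ge\frac32|\nabla|\gamma||^2$ of \cite{Sea} shows that the observation also applies to $v=|\gamma|^{1/2}$. Therefore $\gamma\in L^2$.

We finish with an argument from \cite{Hit}. Let $K$ be a Killing field of the $SO(3)$-action and let $\xi=\iota_K\gamma$. Then $d\xi=\mathcal L_K\gamma$ is anti-self-dual, so Stokes' theorem gives $\|\varphi\,d\xi\|_{L^2}\le C\||d\varphi|\,\xi\|_{L^2}$. The right hand side tends to zero because $|K|=O(|x|)$. Thus $\gamma$ is $SO(3)$-invariant. The principal isotropy group acts on the tangent space by four distinct characters, so it fixes no nonzero $2$-form. Hence $\gamma=0$.
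\end{proof}

Now let $(X,\sigma,L)$ be as in Theorem \ref{thm_glue}. We have $h^{2,0}=0$. Let $H^2_-$ be the $(-1)$-eigenspace of $\sigma$ on $H^2(X;\R)$. By Yau's theorem \cite{Yau}, every K\"ahler class $\kappa\in H^2_-$ contains a unique Ricci-flat K\"ahler metric $g_\kappa$. This metric is $\sigma$-invariant and depends smoothly on $\kappa$.

The submanifold $L$ is totally geodesic and Lagrangian. Choose a holomorphic volume form with $\sigma^*\Omega=\overline\Omega$. It restricts to a real volume form on $L$, and its norm is a constant proportional to $\vol_\kappa(X)^{-1/2}$. Hence $L$ has at least two components, since it is null-homologous, and
\begin{equation}\label{volL}
\vol_\kappa(L)=\mathrm{const}\cdot\vol_\kappa(X)^{1/2}.
\end{equation}

Equip $X\times\R$ with the metric $g_\kappa+dz^2$. We call a tensor on $X\times\R$, or on $(X\setminus L)\times\R$, \emph{basic} if it is invariant under translations in $z$ and under $(\sigma,z\mapsto-z)$.

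\begin{lemma}\label{lem_CY}
On basic tensors, $P$ is nonnegative. Its kernel on $1$-forms is trivial. Its kernel on symmetric $2$-tensors is
\[
\mathcal K_\kappa=\{k_\gamma+s\,dz^2:\ \gamma\in H^2_-,\ s\in\R\},
\]
where $k_\gamma$ is the derivative of $g_\kappa$ in the direction $\gamma$. Each $k_\gamma$ is Hermitian and divergence-free, and has constant trace.
\end{lemma}

\begin{proof}
On a Ricci-flat K\"ahler manifold, $\Delta_E$ corresponds to the Hodge Laplacian on $(1,1)$-forms for Hermitian tensors. For anti-Hermitian tensors it corresponds to twice the $\bar\partial$-Laplacian on $\Lambda^{0,1}\otimes T^{1,0}$; see \cite{Koi} and \cite[Chapter 12]{Bes}. The second kernel vanishes because $h^{2,1}=0$. The first consists of the harmonic $(1,1)$-forms, which are the variations of the Ricci-flat K\"ahler form. The corresponding tensor is $\sigma$-invariant exactly when the form is anti-invariant. On all remaining components, $P$ is the rough Laplacian of $X$. There is no parallel $1$-form on $X$, and $dz$ is not basic.
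\end{proof}

\section{A Rigid Threefold with Null-Homologous Real Locus}\label{sec_example}

Let $Y\subset\PP^7$ be the complete intersection
\begin{align*}
y_0^2&=x_0^2+x_1^2+x_2^2+x_3^2,&y_1^2&=x_0^2+x_1^2-x_2^2-x_3^2,\\
y_2^2&=x_0^2-x_1^2+x_2^2-x_3^2,&y_3^2&=x_0^2-x_1^2-x_2^2+x_3^2 .
\end{align*}
This threefold was studied by van Geemen and Nygaard \cite{vGN}; see also \cite{CFS}. We use from these papers that its singularities are $96$ nodes and that its small resolutions have $b_3=2$.

The nodes are the points where four coordinates vanish. They fall into three sets of $32$, indexed by the partitions $\{0i\,|\,jk\}$ of $\{0,1,2,3\}$. At a node of type $\{0i\,|\,jk\}$, the vanishing coordinates are one of the pairs $(x_0,x_i)$, $(x_j,x_k)$ together with one of the pairs $(y_0,y_i)$, $(y_j,y_k)$. Near the node, they identify $Y$ with a quadric cone in $\mathbb C^4$.

\begin{proposition}\label{prop_example}
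There is a projective small resolution $X\to Y$ defined over $\R$. Together with complex conjugation, it satisfies the hypotheses of Theorem \ref{thm_glue}.
\end{proposition}

\begin{proof}
On $Y$ we have the identity
\begin{equation}\label{factor}
(y_0y_1-y_2y_3)(y_0y_1+y_2y_3)=4(x_0x_1-x_2x_3)(x_0x_1+x_2x_3).
\end{equation}
The four factors vanish simultaneously exactly at the $64$ nodes which are not of type $\{01\,|\,23\}$. Away from these, \eqref{factor} shows that the ideal $(y_0y_1-y_2y_3,\ x_0x_1-x_2x_3)$ is locally principal. At each of the $64$ nodes, the four factors are local coordinates on $\mathbb C^4$ and \eqref{factor} is the equation of the cone. Blowing up the ideal therefore gives a small resolution of these nodes and changes nothing else.

Exchanging the indices $1$ and $2$ gives a second real Weil divisor, which is a plane in the cone at each of the remaining $32$ nodes. Its strict transform is Cartier everywhere else, and we blow it up. The result is a projective small resolution $X$ defined over $\R$. It has trivial canonical bundle by adjunction. It is simply connected, because $Y$ is so by the Lefschetz theorem for complete intersections. Since $b_3=2$, it is rigid. The set $L=X(\R)$ is nonempty, as $(1,0,0,0,1,1,1,1)$ is a smooth real point of $Y$.

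It remains to orient $L$. Forgetting $x_0$ and $y_0$ defines a map $\pi:Y\to Z$ onto
\[
Z=\{y_1^2-2x_1^2=y_2^2-2x_2^2=y_3^2-2x_3^2\}\subset\PP^5 .
\]
It is the quotient map for the group $\Z_2^2$ which changes the signs of $x_0$ and $y_0$. We have
\[
3x_0^2=\sum_{i=1}^3(x_i^2+y_i^2),\qquad y_0^2=x_0^2+\sum_{i=1}^3x_i^2 .
\]
Both right hand sides are positive at real points of $Z$. Thus $\pi^{-1}(Z(\R))=Y(\R)$, and $\pi$ is unramified there.

In the real coordinates $y_i\pm\sqrt2x_i$, the equations of $Z$ read $u_1v_1=u_2v_2=u_3v_3$. So $Z$ is a toric variety with six nodes, and it has a toric small resolution $Z'$ defined over $\R$. The canonical bundle of $Z'$ is the pullback of $\mathcal O(-2)$. As it is the square of a real line bundle, $Z'(\R)$ is orientable. A smooth complete toric variety has no odd integral homology, so $Z'(\R)$ is null-homologous.

Push this cycle forward to $Z$ and apply the transfer of the finite quotient $\pi$. We obtain a null-homologous cycle in $Y$, which is $Y(\R)$ with an orientation of its smooth part. This orients $L$ outside finitely many circles. The circles have codimension two, so the orientation extends over $L$, and $[L]$ maps to zero in $H_3(Y;\Z)$. Finally, $H_3(X;\Z)\to H_3(Y;\Z)$ is injective, because the exceptional set is a disjoint union of $2$-spheres.
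\end{proof}

\section{Approximate Einstein Metrics}\label{sec_approx}

From now on, $(X,\sigma,L)$ is any triple as in Theorem \ref{thm_glue}. Fix a K\"ahler class $\kappa_0\in H^2_-$, to be specified in Lemma \ref{lem_zero}. Let $\kappa$ vary in a small closed ball around $\kappa_0$, and put
\[
\eps=N^{-2}.
\]

Let $\nu$ be the normal bundle of $L$, oriented by the given orientation of $L$. After pulling back $g_\kappa$ and its complex structure by a smooth family of $\sigma$-equivariant diffeomorphisms, we may assume that the fibre metric of $\nu$ and the normal exponential map near $L$ do not depend on $\kappa$. We identify a neighborhood $\{|x|<2\rho_0\}$ of the zero section of $\nu$ with its image in $X$, where $\rho_0$ is small. There, $\sigma$ is the map $x\mapsto-x$. Let $\rho$ be a smooth positive $\sigma$-invariant function on $X\setminus L$ which equals $|x|$ on this neighborhood and is at least $2\rho_0$ elsewhere.

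A \emph{Real} line bundle is a Hermitian line bundle with an antilinear isometric involution covering $\sigma$. On the punctured neighborhood of $L$, the oriented planes $x^\perp\subset\nu$ form such a bundle.

\begin{lemma}\label{lem_bundle}
The Real line bundle $(x^\perp)^{\otimes2}$ extends to a Real line bundle $\mathcal L_0$ over $X\setminus L$.
\end{lemma}

\begin{proof}
Real line bundles over $X\setminus L$ are classified by $H^2((X\setminus L)/\sigma;\wt\Z)$, where the coefficients are twisted by the double cover. Since $[L]=0$, the Thom class in $H^3(X,X\setminus L;\Z)$ is the coboundary of a class $e\in H^2(X\setminus L;\Z)$. This class has degree one on the normal spheres. Let $e'\in H^2((X\setminus L)/\sigma;\wt\Z)$ be its transfer.

The bundle $\nu\cong TL$ is trivial, so its sphere bundle is $L\times S^2$. There, $e=e_0+e_1$, where $e_0$ is the generator of $H^2(S^2)$ and $e_1\in H^2(L)$. The transfer of $e_0$ is the generator of $H^2(\R\PP^2;\wt\Z)$. This is the Euler class of $T\R\PP^2$, that is, the class of $x^\perp$. The transfer of $e_1$ is the product of $e_1$ with the transfer of $1$, which lies in $H^0(\R\PP^2;\wt\Z)=0$. So $2e'$ is the class of the desired extension.
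\end{proof}

Fix an ample Real line bundle $H$ on $X$, for example $H_1\otimes\sigma^*\overline{H_1}$ with $H_1$ ample. After squaring $H$, we may fix a Real trivialization of it near $L$. Let $S_N$ be the unit circle bundle of $\mathcal L_0\otimes H^N$. Near $L$, it is the bundle associated with $\nu$ whose fibre is $S$.

Let $\mathcal A\to L$ be the bundle associated with $\nu$ whose fibre is $A$. Using the rescaling $x\mapsto\eps x$, we identify its end with a part of $S_N/\sigma$. This defines a closed $7$-manifold
\[
M_N=\big(S_N|_{\{\rho>R\eps\}}\big)/\sigma\ \cup\ \mathcal A|_{\{\rho<2\rho_0\}},
\]
where $R$ is a large fixed constant. We call the complement of the first set the \emph{core}. Over each component of $L$, we are free to compose the identification with the rotation by half a period. This choice affects none of the estimates below.

\begin{lemma}\label{lem_pi1}
The identifications can be chosen so that $M_N$ is simply connected.
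\end{lemma}

\begin{proof}
As $L$ has codimension three, $X\setminus L$ is simply connected. So $\pi_1(S_N/\sigma)$ is generated by the fibre $\mathbf i$ and the loop $\mathbf j$ at any one component of $L$. Filling in a component only adds relations. After the first component is filled, we have $\mathbf j=1$ and $\mathbf i^2=\mathbf j^2=1$, so the group is generated by $\mathbf i$ and has order at most two. At a second component we may kill either its loop $\mathbf j'$ or its loop $\mathbf k'=\mathbf i\mathbf j'$. One of these choices kills $\mathbf i$.
\end{proof}

We next choose Real connections, depending smoothly on $\kappa$. On $\mathcal L_0$ we take a connection which near $L$ is the connection $\eta_0$ induced by the normal connection of $g_\kappa$. We denote its curvature by $F^0$.

On $H$ we take a connection whose curvature is the $g_\kappa$-harmonic form $F$ in the class $2\pi c_1(H)$. Near $L$ it is given by a $1$-form $\zeta$ with $\sigma^*\zeta=-\zeta$. The tangential part of $\zeta$ vanishes on $L$, and a Real gauge transformation removes the normal part. So we may assume that $\zeta=O(\rho)$. The resulting connection form $\eta$ on $S_N$ satisfies
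\[
\eps\,d\eta=\eps F^0+\sqrt\eps F,\qquad\text{and}\qquad\eps\eta=\eps\eta_0+\sqrt\eps\,\zeta\quad\text{near }L.
\]

Let $g_L$ be the metric induced on $L$. Extend the fibre metrics $g_\nu$ of $\nu$ and $g_A$ of $\mathcal A$ by zero on the horizontal spaces of the normal connection. Put
\[
G=g_\kappa+\eps^2\eta^2,\qquad G_0=g_L+g_\nu+\eps^2\eta_0^2,\qquad g_{\mathcal A}=g_L+\eps^2g_A .
\]
Let $\chi(\rho)$ be a cutoff function which is $1$ for $\rho\le\rho_0/2$ and $0$ for $\rho\ge\rho_0$. Let $\psi(\rho/\eps)$ be a cutoff function which is $0$ near the core and $1$ for $\rho\ge2R\eps$. The approximate solution is
\begin{equation}\label{approx}
\bar g=\begin{cases}G+\chi\,(g_{\mathcal A}-G_0)&\text{where }\rho\ge2R\eps,\\ g_{\mathcal A}+\psi\,(G-G_0)&\text{on the core and where }\rho\le\rho_0/2.\end{cases}
\end{equation}
The two formulas agree on the overlap.

Extend $|x|$ to a smooth positive $SO(3)$-invariant function on $A$. After multiplication by $\eps$, this extends $\rho$ to a function $r$ on $M_N$, with $r$ comparable to $\eps$ on the core.

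We cover $M_N$ by charts of size comparable to $r$, constructed from $g_{\kappa_0}$. Near the core, they come from coordinates on $L$ and a finite set of charts of $A$. Elsewhere, we trivialize $S_N$ in radial gauge over a ball of radius $c\rho$ in $X$. We then \emph{unwrap the circle}: we treat $\eps$ times the fibre angle as a real coordinate $z$ with $|z|<c\rho$. In these charts $\bar g$ is uniformly equivalent to the Euclidean metric, and $(r\partial)^j\bar g$ is bounded for each $j$.

The notation $O(f)$ stands for a tensor whose components in these charts are bounded by $Cf$. We require such a bound also after applying any fixed number of the operators $r\partial$ and $\partial_\kappa$. All constants are independent of $N$. The exponential error in \eqref{AH} absorbs the factors $r/\eps$ which arise from $r\partial_z$.

Outside the core, $\eps\eta=dz+O(\eps/r+\sqrt\eps\,r)$. Hence
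\begin{equation}\label{outer}
\bar g=g_\kappa+dz^2+O(\eps/r+\sqrt\eps\,r).
\end{equation}
Around a point of $L$, take geodesic coordinates $y$ on $L$ and a radially parallel frame of $\nu$. Since $L$ is totally geodesic, on $\{|y|\le Cr\}$ we have
\begin{equation}\label{inner}
g_\kappa=dy^2+dx^2+O(r^2),\qquad\bar g=dy^2+\eps^2g_A+O(r^2+\sqrt\eps\,r),
\end{equation}
where the second expression refers to the product $\R^3\times A$. For this, note that the normal connection form is $O(r)$ and that the rotation fields on $(A,\eps^2g_A)$ have length $O(r)$. The coordinates in \eqref{inner} depend smoothly on $\kappa$. After rescaling by $r^{-1}$, their transition maps to the fixed charts are bounded with all derivatives, so estimates carry over to the fixed charts.

For a basic symmetric $2$-tensor $k$ over $X\setminus L$, let $\wt k$ be the tensor on $M_N$ obtained by replacing $dz$ with $\eps\eta$ and multiplying by $\psi$. Define the basic tensors
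\begin{gather}
T=\frac2\rho\,(dz^2-g_\nu),\notag\\
E=D\Ric_{g_\kappa+dz^2}(\chi T)+\tfrac14|F|^2dz^2-\tfrac12F\circ F+E'.\label{defE}
\end{gather}
Here $|F|^2=F_{ij}F^{ij}$ and $(F\circ F)_{ij}=F_{il}F_j{}^l$. The term $E'$ is a universal multiple of the symmetric product of $\delta F^0$ and $dz$. Neither $T$ nor $E$ depends on $N$.

\begin{proposition}\label{prop_ric}
We have $E=O(\rho^{-1})$ and
\[
\Ric_{\bar g}=\eps\wt E+O\big(\eps^{1+a/2}r^{-2-a}\big).
\]
\end{proposition}

\begin{proof}
In the flat model, the tensor $\frac2{|x|}(dz^2-dx^2)$ is harmonic and lies in the kernel of $\beta$, and $d\eta_0$ is coclosed. In the coordinates \eqref{inner}, the actual data differ from the model by relative errors $O(\rho^2)$. Hence $E=O(\rho^{-1})$, and also
\begin{equation}\label{betaT}
\beta(\chi T)=O(1).
\end{equation}

Suppose that $r\le\sqrt\eps$. The product metric in \eqref{inner} is Ricci-flat, so $\Ric_{\bar g}=O(1+\sqrt\eps/r)$. This term and $\eps\wt E$ are both $O(\eps^{1+a/2}r^{-2-a})$ in this region.

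Suppose that $r\ge\sqrt\eps$, and write $B=\eps F^0+\sqrt\eps F$. By the formula for the Ricci tensor of a circle bundle \cite[9.36]{Bes}, $\Ric_G$ has horizontal part $-\frac12B\circ B$ and vertical part $\frac14|B|^2$. Its mixed part is a multiple of $\delta B=\eps\,\delta F^0$, and this defines $E'$. Moreover, $F^0=O(r^{-2})$, and \eqref{AH} gives
\[
\chi\,(g_{\mathcal A}-G_0)=\eps\chi T+O(\eps^2r^{-2}+\eps^{3/2}).
\]
Taylor expansion of the Ricci tensor at $G$, together with \eqref{outer}, now yields
\[
\Ric_{\bar g}=\eps\wt E+O(\eps^2r^{-4}+\eps^{3/2}r^{-2}).
\]
For $r\ge\sqrt\eps$, the error has the required size.
\end{proof}

\section{Uniform Estimates for the Linearized Equation}\label{sec_linear}

Fix $\alpha\in(0,1)$. Let $C^{j,\alpha}_b$ be the H\"older space whose norm is the supremum, over all charts, of $r^b$ times the $C^{j,\alpha}$-norm of the components in the coordinates rescaled by $r^{-1}$. Interior elliptic estimates in the charts hold with constants independent of $N$.

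We write $(\cdot,\cdot)_M$ and $(\cdot,\cdot)_X$ for the $L^2$-products divided by the total volume. The volume of $M_N$ is asymptotic to $\pi\eps\vol(X)$, and the set $\{r\le t\}$ makes up a fraction at most $Ct^3$ of it. Thus the average of $r^{-b}$ is bounded for $b<3$, and the average of $r^{-3-a}$ is at most $C\eps^{-a}$. In particular, suppose that two sequences of tensors converge locally uniformly away from $L$ to basic tensors, and that the product of their norms is at most $Cr^{-b}$ with $b<3$. Then their products $(\cdot,\cdot)_M$ converge to the product $(\cdot,\cdot)_X$ of the limits.

The next lemma is used for both existence and stability.

\begin{lemma}\label{lem_compact}
Consider a sequence $N\to\infty$ with $\kappa_N\to\kappa$, and metrics $g_N'$ on $M_N$ such that $g_N'-\bar g\to0$ in $C^{2,\alpha}_0$. Let $P$ be taken with respect to $g_N'$. Suppose that $m_N\ge0$ and that $h_N$ are $1$-forms or symmetric $2$-tensors with
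\[
\sup r^a|h_N|=1,\qquad\sup r^{2+a}|(P+m_N)h_N|\longrightarrow0 .
\]
Then the $h_N$ are not $1$-forms, and a subsequence converges locally uniformly away from $L$ to a nonzero element of $\mathcal K_\kappa$.
\end{lemma}

\begin{proof}
Let $p_N$ be a point where $r^a|h_N|=1$. The function $r^{-a}$ touches $|h_N|$ from above at $p_N$. By Kato's inequality,
\begin{equation}\label{maxpr}
m_Nr^2+r^{2+a}\Delta r^{-a}\le Cr^2|\Rm|+o(1)\qquad\text{at }p_N .
\end{equation}
In particular, $m_Nr(p_N)^2$ is bounded. After passing to a subsequence, one of three cases occurs.

Suppose first that $r(p_N)/\eps$ is bounded. By \eqref{inner}, the pointed manifolds $(M_N,\eps^{-2}g_N',p_N)$ converge to $A\times\R^3$. By interior estimates, the suitably rescaled $h_N$ converge in $C^1_{\mathrm{loc}}$ to a nonzero solution as in Lemma \ref{lem_AH}, with $m=\lim\eps^2m_N$. This is impossible.

Suppose next that $r(p_N)/\eps\to\infty$ and $r(p_N)\to0$. By \eqref{outer} and \eqref{inner}, the rescaled metric in a chart at $p_N$ converges in $C^2$ to the Euclidean one, and $r$ becomes the distance to a subspace of codimension three. So $r^2|\Rm|\to0$ and $r^{2+a}\Delta r^{-a}\to a(1-a)>0$ at $p_N$. This contradicts \eqref{maxpr}.

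Therefore $r(p_N)$ is bounded below, and we may assume that $m_N\to m$. By \eqref{outer} and interior estimates, a subsequence of $h_N$ converges in $C^1$ on the charts away from $L$. The limit is independent of $z$, since the period $2\pi\eps$ tends to zero. The transition maps converge to those of $X\times\R$. So the limit is a nonzero basic tensor $h$ over $X\setminus L$, with $(P+m)h=0$ and $|h|\le\rho^{-a}$.

The equation holds weakly across $L$, because cutting off a test section at distance $t$ from $L$ produces an error $O(t^{1-a})$. Hence $h$ is smooth on $X$, and Lemma \ref{lem_CY} finishes the proof.
\end{proof}

Let $k_1,\dots,k_d$ be the basis of $\mathcal K_\kappa$ given by $dz^2$ and a fixed basis of $H^2_-$. It depends smoothly on $\kappa$. By \eqref{outer}, we have $\Delta_E\wt k_j=O(\eps r^{-3}+\sqrt\eps\,r^{-1})$. This also covers the region where $\psi$ is not constant, as $r$ is comparable to $\eps$ there. Integration by parts gives
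\begin{equation}\label{almost_kernel}
|(\Delta_Eh,\wt k_j)_M|\le C\sqrt\eps\,\sup r^a|h| .
\end{equation}

\begin{proposition}\label{prop_inverse}
For large $N$, the map
\[
(h,c)\longmapsto\Big(\tfrac12\Delta_Eh-\sum_jc_j\wt k_j,\ \big((h,\wt k_j)_M\big)_j\Big),
\]
defined using $\bar g$, is an isomorphism $C^{2,\alpha}_a\times\R^d\to C^{0,\alpha}_{a+2}\times\R^d$. Its inverse is bounded uniformly in $N$ and $\kappa$.
\end{proposition}

\begin{proof}
The map is Fredholm of index zero, so it suffices to bound it from below. Suppose that a sequence $(h,c)$ of norm one, with $N\to\infty$, has images tending to zero. Pair the first component with $\wt k_i$. By \eqref{almost_kernel} and the convergence of the Gram matrix of the $\wt k_j$, we get $c\to0$. Hence $\Delta_Eh\to0$ in $C^{0,\alpha}_{a+2}$, and by the Schauder estimates $\sup r^a|h|$ is bounded below. Lemma \ref{lem_compact} produces a nonzero limit in $\mathcal K_\kappa$. By the second component of the map, this limit is orthogonal to $\mathcal K_\kappa$, a contradiction.
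\end{proof}

\section{Reduction to Finite Dimensions}\label{sec_reduction}

We look for an Einstein metric $\bar g+h$ with Einstein constant $\eps\ell$, where $\ell$ ranges over a compact interval. Define
\[
\Phi(\kappa,\ell,h)=\Ric_{\bar g+h}-\eps\ell\,(\bar g+h)+\delta^*_{\bar g+h}\beta_{\bar g}(h).
\]
The leading obstruction to solving $\Phi=0$ is the linear form
\[
\mathcal C_{\kappa,\ell}(k)=(E,k)_X-\ell\tr k,\qquad k\in\mathcal K_\kappa .
\]
Define $c^\infty(\kappa,\ell)\in\R^d$ by $\sum_jc_j^\infty(k_j,k)_X=\mathcal C_{\kappa,\ell}(k)$ for all $k\in\mathcal K_\kappa$. There are as many parameters $(\kappa,\ell)$ as components of $c^\infty$.

\begin{proposition}\label{prop_reduce}
For large $N$ there are $h$ and $c$, depending smoothly on $(\kappa,\ell)$, such that
\begin{equation}\label{solved}
\Phi(\kappa,\ell,h)=\eps\sum_jc_j\wt k_j .
\end{equation}
The tensor $h$ and its derivatives in $(\kappa,\ell)$ up to order two have $C^{2,\alpha}_a$-norm at most $C\eps$. As $N\to\infty$, the functions $c$ converge to $c^\infty$ in $C^1$.
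\end{proposition}

\begin{proof}
By \eqref{lin_ric},
\[
\Phi(\kappa,\ell,h)=\Ric_{\bar g}-\eps\ell\bar g+\tfrac12\Delta_Eh+Q(h),
\]
where $Q(h)$ consists of $\frac12(\Ric_{\bar g}\circ h+h\circ\Ric_{\bar g})-\eps\ell h$ and terms which are at least quadratic in $h$. By Proposition \ref{prop_ric}, the tensor $\Ric_{\bar g}-\eps\ell\bar g$ and its parameter derivatives have norm at most $C\eps$ in $C^{0,\alpha}_{a+2}$.

Recall that $r\ge\eps/C$. Hence, on a ball of radius $C_1\eps$ in $C^{2,\alpha}_a$, the map $Q$ into $C^{0,\alpha}_{a+2}$ has Lipschitz constant at most $C(C_1)\eps^{1-a}$. Proposition \ref{prop_inverse} and the contraction principle give a solution of \eqref{solved} with $(h,\wt k_j)_M=0$ and $\|h\|+\eps|c|\le C\eps$.

The solution depends smoothly on the parameters by the implicit function theorem. Differentiate the system once or twice. The linearized operator is uniformly invertible. All other terms have norm at most $C\eps$: they are parameter derivatives of $\Ric_{\bar g}-\eps\ell\bar g$, or they contain a factor which has already been bounded by $C\eps$. The second derivative of $Q$ in $h$ contributes only $O(\eps^{2-a})$. This proves the bounds on the derivatives of $h$, and it shows that $c$ is bounded in $C^2$.

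Now pair \eqref{solved} with $\wt k_i$ and divide by $\eps$. The term $\Delta_Eh$ contributes $O(\sqrt\eps)$ by \eqref{almost_kernel}. We have $|Q(h)|\le C\eps^2r^{-2-2a}$ with $2+2a<3$, so $Q(h)$ contributes $O(\eps)$. By Proposition \ref{prop_ric}, the remaining terms converge to $\mathcal C_{\kappa,\ell}(k_i)$. Thus $c\to c^\infty$ uniformly, and the $C^2$-bound gives convergence in $C^1$.
\end{proof}

To compute $\mathcal C$, we introduce the functions
\[
u(\kappa)=\tfrac14(F,F)_X,\qquad W(\kappa)=\frac{4\pi\vol_\kappa(L)}{\vol_\kappa(X)},\qquad\Psi=u-2W-2\ell\log\vol_\kappa(X).
\]

\begin{lemma}\label{lem_obstruction}
For $k=k_\gamma+s\,dz^2\in\mathcal K_\kappa$, we have
\[
\mathcal C_{\kappa,\ell}(k)=d_\kappa\Psi(\gamma)+(u-W-\ell)\,s .
\]
\end{lemma}

\begin{proof}
We consider the terms of \eqref{defE} in turn. The mixed term $E'$ is pointwise orthogonal to $k$.

The first term is $\frac12\Delta_E(\chi T)-\delta^*\beta(\chi T)$. Pair it with $k$ and integrate by parts over $\{\rho>t\}$. Since $\Delta_Ek=0$ and $\delta k=0$, only boundary terms remain. By \eqref{betaT} and $T=O(\rho^{-1})$, they equal
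\[
\frac12\int_{\{\rho=t\}}\langle\nabla_{\partial_\rho}T,k\rangle+O(t)\ \longrightarrow\ 4\pi\int_L(\tr_\nu k_\gamma-s)\qquad(t\to0).
\]
As $L$ is Lagrangian and $k_\gamma$ is Hermitian, $\tr_\nu k_\gamma=\frac12\tr k_\gamma$, which is constant. So this term contributes $W(\frac12\tr k_\gamma-s)$. By \eqref{volL}, this equals $-2\,dW(\gamma)-Ws$.

When $\kappa$ varies, $F$ changes by an exact form, which is orthogonal to $F$. The volume form changes by a constant factor. Hence $du(\gamma)=-\frac12(F\circ F,k_\gamma)_X$, and the two terms involving $F$ contribute $du(\gamma)+us$. Finally, $\tr k=2\,d\log\vol_\kappa(X)(\gamma)+s$.
\end{proof}

\begin{lemma}\label{lem_zero}
There are a positive multiple $\kappa_0$ of $c_1(H)$ and a number $\ell_0>0$ such that $(\kappa_0,\ell_0)$ is a nondegenerate zero of $c^\infty$. At this point, for all trace-free $k=k_\gamma+s\,dz^2\in\mathcal K_{\kappa_0}$ and all $\gamma'\in H^2_-$,
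\begin{equation}\label{hessian}
\sum_j\partial_{\gamma'}c_j^\infty\,(k_j,k)_X=6\ell_0\,(k_{\gamma'},k_\gamma)_X .
\end{equation}
\end{lemma}

\begin{proof}
When $\kappa$ is multiplied by $e^t$, the function $u$ is multiplied by $e^{-2t}$ and $W$ by $e^{-3t/2}$. So there is a unique positive multiple $\kappa_0$ of $c_1(H)$ at which $8u=9W$. Define $\ell_0>0$ by
\[
u(\kappa_0)=9\ell_0,\qquad W(\kappa_0)=8\ell_0 .
\]

The Hodge--Riemann relations for the harmonic $(1,1)$-form $F$ give
\[
u(\kappa)=\frac92\Big(\frac{[F]\,\kappa^2}{\kappa^3}\Big)^2-3\,\frac{[F]^2\kappa}{\kappa^3},\qquad\vol_\kappa(X)=\frac{\kappa^3}6 .
\]
Write $\kappa=e^t(\kappa_0+\gamma_0)$ with $\gamma_0\kappa_0^2=0$. Put
\[
q=(k_{\gamma_0},k_{\gamma_0})_X=-12\,\gamma_0^2\kappa_0/\kappa_0^3,
\]
where the product is taken at $\kappa_0$. This is a positive definite quadratic form in $\gamma_0$. Since $[F]$ is a multiple of $\kappa_0$, we find, up to terms of third order in $\gamma_0$,
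\[
u=9\ell_0e^{-2t}\Big(1+\frac q2\Big),\qquad W=8\ell_0e^{-3t/2}\Big(1+\frac q8\Big),\qquad\frac{\vol_\kappa(X)}{\vol_{\kappa_0}(X)}=e^{3t}\Big(1-\frac q4\Big).
\]
Consequently, up to terms of third order in $(t,\gamma_0,\ell-\ell_0)$ in the first line and of second order in the second,
\begin{align*}
\Psi(\kappa,\ell)-\Psi(\kappa_0,\ell)&=3\ell_0\,q-6(\ell-\ell_0)\,t,\\
u-W-\ell&=-6\ell_0\,t-(\ell-\ell_0).
\end{align*}
Here the coefficients of $\ell_0t$ and $\ell_0t^2$ in the first line are $-18+24-6=0$ and $18-18=0$.

By Lemma \ref{lem_obstruction}, $(\kappa_0,\ell_0)$ is a zero of $c^\infty$. The Jacobian of $(d_\kappa\Psi,\ u-W-\ell)$ splits into two blocks. The block for $\gamma_0$ is the positive definite form $6\ell_0q$. The block for $(t,\ell)$ is
\[
\begin{pmatrix}0&-6\\-6\ell_0&-1\end{pmatrix}.
\]
So the zero is nondegenerate.

Finally, let $\gamma=t\kappa_0+\gamma_0$ and $\gamma'=t'\kappa_0+\gamma_0'$. Then $k_\gamma=tg_{\kappa_0}+k_{\gamma_0}$, and $\tr k=0$ means that $s=-6t$. The left hand side of \eqref{hessian} equals
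\[
6\ell_0(k_{\gamma_0'},k_{\gamma_0})_X+(-6\ell_0t')(-6t)=6\ell_0(k_{\gamma'},k_\gamma)_X .\qedhere
\]
\end{proof}

\section{Proof of the Existence and Stability Theorems}\label{sec_proofs}

By Proposition \ref{prop_example}, Theorems \ref{thm_diam} and \ref{thm_stab} follow from Theorem \ref{thm_glue}. We split the proof of the latter into two statements.

\begin{theorem}\label{thm_exist}
For large $N$ there are parameters $(\kappa_N,\ell_N)\to(\kappa_0,\ell_0)$ for which $\hat g=\bar g+h$ is a smooth Einstein metric on $M_N$ with Einstein constant $\eps\ell_N$. It has no nontrivial Killing fields.
\end{theorem}

\begin{proof}
By Proposition \ref{prop_reduce} and Lemma \ref{lem_zero}, the function $c$ has a zero $(\kappa_N,\ell_N)$ converging to $(\kappa_0,\ell_0)$. At this zero $\Phi=0$. This is an elliptic equation, so $h$ is smooth. Moreover,
\[
\|\hat g-\bar g\|_{C^{2,\alpha}_0}\le C\eps^{1-a},\qquad r^2|\Ric_{\hat g}|\le C\eps^{1-a}.
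\]

Let $\xi=\beta_{\bar g}(h)$. Applying the Bianchi operator of $\hat g$ to $\Phi=0$ gives $\Delta\xi=\Ric_{\hat g}(\xi)$. Hence
\[
\sup r^{2+a}|\Delta\xi|\le C\eps^{1-a}\sup r^a|\xi| .
\]
By Lemma \ref{lem_compact}, $\xi=0$ for large $N$, so $\hat g$ is Einstein. The $1$-form dual to a Killing field satisfies the same equation as $\xi$, and therefore vanishes as well.
\end{proof}

\begin{theorem}\label{thm_spectrum}
Let $\mu$ be an eigenvalue of $\Delta_E$ on the TT-tensors of $(M_N,\hat g)$, chosen for each $N$ in a sequence $N\to\infty$. If $\mu/\eps$ is bounded above, then $\mu/\eps\to12\ell_0$.
\end{theorem}

\begin{proof}
It suffices to prove the claim along a subsequence. Let $w$ be a TT eigentensor with $\sup r^a|w|=1$. Apply Lemma \ref{lem_compact} with $m_N=\max(-\mu,0)$. A subsequence of the $w$ converges to a nonzero $k=k_\gamma+s\,dz^2\in\mathcal K_{\kappa_0}$. This limit is trace-free, so $\gamma\ne0$.

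Let $v$ be the derivative of the family $\bar g+h$ with respect to $\kappa$ in the direction $\gamma$, taken at $(\kappa_N,\ell_N)$. By \eqref{approx} and Proposition \ref{prop_reduce}, $|v|$ is uniformly bounded, and $v$ converges locally uniformly away from $L$. Its limit is $k_\gamma$ plus a Lie derivative of $g_{\kappa_0}$, which comes from the diffeomorphisms chosen at the beginning of Section \ref{sec_approx}. Since $k_\gamma$ is divergence-free,
\[
(w,v)_M\longrightarrow(k_\gamma,k_\gamma)_X>0 .
\]

We now differentiate \eqref{solved} in the same direction. At $(\kappa_N,\ell_N)$, the metric is Einstein, $c=0$ and $\beta_{\bar g}(h)=0$. So by \eqref{lin_ric} there is a $1$-form $\xi$ with
\[
\tfrac12\Delta_Ev+\delta^*\xi=\eps\sum_j\partial_\gamma c_j\,\wt k_j,
\]
where the operators are those of $\hat g$. Pairing with the divergence-free eigentensor $w$ gives
\[
\frac\mu{2\eps}\,(w,v)_M=\sum_j\partial_\gamma c_j\,(w,\wt k_j)_M .
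\]
By the $C^1$-convergence of $c$ and by \eqref{hessian}, the right hand side tends to $6\ell_0(k_\gamma,k_\gamma)_X$. Hence $\mu/\eps\to12\ell_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_glue}]
Choose $M_N$ to be simply connected, as in Lemma \ref{lem_pi1}, and put
\[
g_N=\tfrac16\,\eps\ell_N\,\hat g .
\]
Then $\Ric_{g_N}=6g_N$, and there are no nontrivial Killing fields.

Outside the core, $\hat g$ is uniformly equivalent to $G$, whose circle fibres have length $2\pi\eps$. Away from $L$, it converges to $g_{\kappa_0}+dz^2$ in the charts. The fibres of the core over $L$ have diameter $O(\eps)$, and the projection of the core to $L$ is uniformly Lipschitz. Hence $(M_N,\hat g)$ converges to $(X,g_{\kappa_0})/\sigma$ in the Gromov--Hausdorff sense. Since $\eps=N^{-2}$ and $\ell_N\to\ell_0>0$, this gives the asserted limit and the diameter bounds. The eigenvalue bound follows from the inequality $\lambda_1\ge\pi^2/\diam^2$, which holds for nonnegative Ricci curvature \cite{ZY}.

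Passing from $\hat g$ to $g_N$ multiplies eigenvalues by $6/(\eps\ell_N)$. So Theorem \ref{thm_spectrum} gives $\liminf\mu_N\ge72$. For large $N$, the metric $g_N$ is therefore strictly stable, and $\lambda_1>12$.

A closed, strictly stable Einstein manifold with Einstein constant $\lambda>0$ and $\lambda_1>2\lambda$ is dynamically stable. Indeed, the second variation of Perelman's shrinker entropy is then negative definite modulo diffeomorphisms and scaling \cite{CH}. In particular there are no infinitesimal solitonic deformations, and the stability theorems of \cite{K15,K20} apply. Finally, every strictly stable Einstein manifold with $\lambda>0$ has the local volume comparison property \cite{Yuan}.
\end{proof}

\end{document}
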